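\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\SUBT}{\mathit{SUBT}}

\begin{document}
\title{The Integrality Gap of the Subtour LP for the 1,2-TSP is $10/9$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the integrality gap of the subtour LP for the symmetric traveling salesman problem with edge costs 1 and 2. Qian, Schalekamp, Williamson and van Zuylen conjectured that the gap is $10/9$, the value attained by an instance on nine cities, and proved an upper bound of $5/4$. We prove their conjecture, for every number of cities and with no assumption on the LP solution. In particular, a graph on $n$ vertices that supports a point of the subtour polytope is Hamiltonian or can be covered by at most $n/9$ disjoint paths. The proof uses no computer search.
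\end{abstract}

\section{Introduction}
In the traveling salesman problem (TSP) we are given a set $V$ of $n$ cities and a cost $c(e)$ for each pair of cities, and we look for a cheapest tour through all of them. The standard lower bound is the subtour LP of Dantzig, Fulkerson and Johnson~\cite{DFJ}. Writing $\delta(S)$ for the set of edges that leave $S$, it is
\[
(\SUBT)\qquad \min\Big\{\sum_e c(e)x(e):\ x(\delta(v))=2\ \ \forall v\in V,\quad x(\delta(S))\ge2\ \ \forall\,\emptyset\ne S\subsetneq V,\quad x\ge0\Big\}.
\]
Its integrality gap on a class of instances is the largest ratio between the cost of an optimal tour and the LP value. For metric costs, Wolsey's analysis~\cite{Wolsey} of Christofides' algorithm bounds the gap by $\frac32$, and Karlin, Klein and Oveis Gharan~\cite{KKO} showed that it is slightly smaller. The conjectured value is $\frac43$. If tours are replaced by 2-matchings, the worst ratio is exactly $\frac{10}9$, by a theorem of Schalekamp, Williamson and van Zuylen~\cite{SWZ}.

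This paper is about the 1,2-TSP, in which every cost is 1 or 2. Papadimitriou and Yannakakis~\cite{PY} gave a $\frac76$-approximation algorithm. Berman and Karpinski~\cite{BK} improved the factor to $\frac87$, and Zhong~\cite{Zhong} recently obtained $\frac{11}{10}+\varepsilon$. These analyses compare with an optimal tour and do not bound the integrality gap, which is at least $\frac{10}9$~\cite{Williamson}. For the lower bound, join two triangles by three disjoint paths of length two and give these edges cost 1. The value $\frac12$ on the triangles and 1 on the paths is an LP solution of cost 9, but the graph has no Hamiltonian cycle.

Qian, Schalekamp, Williamson and van Zuylen~\cite{QSWZ} conjectured that this example is the worst one. They proved an upper bound of $\frac54$, which to our knowledge is the best general bound in the literature. They also verified the conjecture by computer for $n\le12$, and proved it when the LP optimum is a fractional 2-matching of a special form. Mnich and M\"omke~\cite{MM} proved it when the LP value is $n$ and an optimal solution has subcubic support. We prove it in general.

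\begin{theorem}\label{thm:main}
The integrality gap of the subtour LP for the 1,2-TSP is $\frac{10}9$.
\end{theorem}

The task is to cover the graph of cost-1 edges by few paths. Give each vertex one unit of weight, and charge $\frac92$ units for each end of a path. We move the LP solution towards a fractional 2-matching while keeping a weakened form of the subtour constraints, and we contract a set whenever its constraint becomes tight. A set of three or four vertices is contracted when its cut has value 2, and will be traversed by a path. A cycle on five or more vertices is contracted when its cut has value 1. It pays for one end and needs only one edge.

At the end of this process the fractional edges form odd cycles, each of which forces an additional end. If every node on these cycles still has weight $\frac32$, the rounding argument of Qian et al.\ pays for them. The difficulty is that a contracted 5-cycle has only $\frac12$ left. An odd triangle may contain three, two or one of these. We exclude the first two cases by further constraints. For the third, we remember which pairs of edges allow a path to pass through the 5-cycle, and show by counting variables that this information can be kept until the 5-cycle can be removed at no loss.

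Several ingredients come from earlier work. Attaching a cycle by a single edge is the idea of~\cite{PY}, and charging paths to vertices is used in~\cite{BK,MM}. Our contractions are modeled on the shrinking of blossoms~\cite{Edmonds}, the critical graphs of Cornu\'ejols and Pulleyblank~\cite{CP}, and Takazawa's treatment of Hamilton-laceable sets~\cite{Takazawa}. The counting argument extends the half-integrality of fractional matchings~\cite{Balinski} in the manner of iterative rounding~\cite{LRS}. Lemma~\ref{lem:conflict} and the last step of our rounding adapt arguments of~\cite{QSWZ}.

Section~\ref{sec:prelim} contains preliminaries, and Section~\ref{sec:states} defines the contracted solutions. Section~\ref{sec:half} shows that a minimal one is half-integral. We distribute the weight in Section~\ref{sec:weights} and round in Section~\ref{sec:round}, which proves Theorem~\ref{thm:main} up to an additive $\frac13$. Section~\ref{sec:exact} removes the additive term, and Section~\ref{sec:conc} lists open questions.

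\section{Preliminaries}\label{sec:prelim}
For at most five cities every point of the subtour polytope is a convex combination of tours~\cite{GP}, so we assume $n\ge6$. Let $G=(V,E)$ be the graph of cost-1 edges. A \emph{cover} of $U\subseteq V$ is a partition of $U$ into paths of $G$. Every path, even a single vertex, has two \emph{ends}. Let $\mu$ be the least number of paths in a cover of $V$.

Fix an optimal solution $x^*$ of $(\SUBT)$. Let $s_v$ be its value on the cost-2 edges at $v$, and let $s=\sum_v s_v$. The LP value is $n+s/2$, and there is a tour of cost at most $n+\mu$. Theorem~\ref{thm:main} therefore follows from the next statement.

\begin{theorem}\label{thm:cover}
If $G$ has no Hamiltonian cycle, then $9\mu\le n+5s$.
\end{theorem}

Assume from now on that $G$ is not Hamiltonian. We replace the cost-2 edges by edges to a new vertex outside $V$, the \emph{root}. Each $v$ is joined to the root by two parallel \emph{slack edges} of value $s_v/2$. Call the resulting vector $x^0$. The set $\delta(U)$ always includes edges to the root, so $x^0(\delta(v))=2$ and $x^0(\delta(U))\ge2$ for $\emptyset\ne U\subsetneq V$. We write $x(A,B)$ for the value of the edges between $A$ and $B$. A \emph{1-edge} is an edge of value 1.

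Two edges of $\delta(U)$ form a \emph{through pair} of $U$ if their endpoints in $U$ are the two ends of a Hamiltonian path of $G[U]$. A \emph{pentagon} is the vertex set of a 5-cycle of $G$. The following lemma is proved in Appendix~\ref{app:small}.

\begin{lemma}\label{lem:small}
Let $x\ge0$ satisfy $x(\delta(v))=2$ for all $v\in U$, and $x(\delta(S))\ge2$ for all $S\subseteq U$ with $1\le|S|\le4$.
\begin{enumerate}
\item[(a)] If $|U|\in\{3,4\}$ and $x(\delta(U))=2$, the positive edges of $\delta(U)$ can be partitioned into \emph{classes} of value at most 1, so that edges with the same endpoint in $U$ are in the same class and any two edges from different classes form a through pair.
\item[(b)] If $U$ is a pentagon, $x$ restricted to $\delta(U)$ is a nonnegative combination of through pairs.
\item[(c)] Given two through pairs of a pentagon, some edge of the first forms a through pair with some edge of the second.
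\end{enumerate}
\end{lemma}

We use two kinds of sets that pay for ends. A set $U$ is \emph{critical} with $j$ paths if every $p\in U$ is an end in some cover of $U$ by at most $j$ paths, and either $|U|\ge9j-3$, or $U$ is a pentagon and $j=1$. It has $2j-1$ \emph{paid ends}.

A pair $(W,z)$ with $z\notin W$ is an \emph{antenna} with \emph{apex} $z$ and $j$ paths if $|W|\ge9j+1$ and
\begin{enumerate}
\item[(A1)] $W$ has a cover by at most $j$ paths;
\item[(A2)] for each $p\in W$, the set $W+z$ has a cover by at most $j+1$ paths in which $p$ and $z$ are ends of different paths;
\item[(A3)] $W+z$ has a cover by at most $j$ paths.
\end{enumerate}
It has $2j$ paid ends. The basic example is two adjacent pentagons that are both adjacent to $z$.

The \emph{weight} of $U$ or $W$ is its size minus $\frac92$ times its number of paid ends. A pentagon has weight $\frac12$, other critical sets have weight at least $\frac32$, and the weight of an antenna is a positive integer.

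\begin{lemma}\label{lem:closure}
Let $(W_0,z_0)$ be an antenna. If $U$ is critical, contains $z_0$ and is disjoint from $W_0$, then $U\cup W_0$ is critical. If $(W,z)$ is an antenna, $z_0\in W$ and $W+z$ is disjoint from $W_0$, then $(W\cup W_0,z)$ is an antenna. In both cases the weights add.
\end{lemma}
\begin{proof}
When the prescribed end $p$ lies in $W_0$, take the cover (A2) of $W_0+z_0$ and glue it at $z_0$ to the cover of $U$ or $W+z$ with prescribed end $z_0$. All other required covers are obtained by adding the cover (A1) of $W_0$.
\end{proof}

\section{States and reductions}\label{sec:states}
A \emph{state} consists of a partition of $V$ into \emph{parts} and a vector $x$ satisfying (S0)--(S5) below. There are four kinds of parts.
\begin{itemize}
\item A \emph{block} has one, three or four vertices. Its vertices are \emph{live}. A block with one vertex is a \emph{singleton}.
\item A \emph{terminal} is a critical set. If it is a pentagon, it is a \emph{5-terminal}.
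\item An \emph{antenna part} is the set $W$ of an antenna $(W,z)$ with a live apex.
\item A \emph{retired pentagon} $C$ comes with one or two \emph{ears}. An ear is a pair of live vertices that are adjacent in $G$ to each other and to $C$. A \emph{single} retired pentagon has an ear $(u,v)$ and an edge $g\in\delta(C)$ that forms a through pair with an edge to $u$. A \emph{double} one has ears $(u,v)$ and $(u^*,v^*)$, and a through pair whose edges go to $u$ and $u^*$. These vertices are distinct, except that $v=v^*$ is allowed when $u,u^*$ are not singletons joined by a 1-edge.
\end{itemize}

The vector $x$ has entries in $[0,1]$ and lives on the \emph{state graph}, which is obtained from $G$ and the slack edges as follows. Contract each block and each terminal; edges remember their original endpoints. Replace each antenna part $W$ with apex $z$ by two nodes $m,h$ and three edges $mh,mz,hz$. The edges from $W$ to $z$ are deleted, and all other edges leaving $W$ are attached to $h$. Finally, delete each retired pentagon. Its edge $g$ is attached to the root instead and is called an \emph{option edge}. Each of its ears joins each of its two vertices to the root by an \emph{anchor}, an edge of fixed value 1.

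Terminals and the nodes $m,h$ are called \emph{stops}. A singleton $z$ is \emph{capped} if $x(mz)=1$ for some antenna part with apex $z$.

A critical set is \emph{admissible} if it is a union of at least two non-retired parts, has no anchored vertex, and contains the apex of every antenna part in it. For an antenna $(W,z)$ to be admissible we require that $z$ is live, $W$ has no anchored vertex, $W+z$ contains the apex of every antenna part in $W$, and the weight is at least 3 if $z$ is anchored. In addition it must be of one of two types.
\begin{enumerate}
\item[(i)] $W$ is a union of at least two non-retired parts. We put $\zeta=x(z,W)$.
\item[(ii)] $z$ lies in a block of size three, and $W+z$ is a union of non-retired parts. We let $2-\zeta$ be the value of the edges at $z$ that leave $W+z$.
\end{enumerate}
In both cases $\alpha$ denotes the value of the edges that leave $W$ and do not end at $z$.

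A triple $(C,u,v)$ is \emph{dangerous} if $C$ is a 5-terminal, $u$ and $v$ are uncapped live vertices in different blocks, $0<x(uv)<1$, both $x(C,u)$ and $x(C,v)$ are positive, and no through pair of $C$ consists of an edge to $u$ and an edge to $v$. The conditions are as follows.
\begin{enumerate}
\item[(S0)] Every stop has degree 1 and every block has degree 2. The positive edges at a block of size three or four are partitioned into classes as in Lemma~\ref{lem:small}(a). At a singleton each edge is its own class. Every antenna part has $x(mh)\,x(hz)=0$.
\item[(S1)] $x(\delta(U))\ge2$ for each union $U$ of at least two blocks with $|U|\in\{3,4\}$.
\item[(S2)] $x(\delta(U))\ge1$ for each admissible critical set $U\ne V$.
\item[(S3)] $\alpha\ge\min\{\zeta,2-\zeta\}$ for each admissible antenna.
\item[(S4)] For each 5-terminal $C$, the state specifies a decomposition of $x$ on $\delta(C)$ as a positive combination of single edges, called \emph{unpaired}, and through pairs. No pair has both edges going to the same live vertex. In no dangerous triple $(C,u,v)$ do both $u$ and $v$ have an unpaired edge to $C$.
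\item[(S5)] Summing over the single retired pentagons,
\begin{equation}\label{eq:budget}
5\,x(\text{slack edges})+\sum\big(1-3x(g)\big)\le5s .
\end{equation}
Anchored vertices have no fractional edges. An antenna part with an anchored apex and $x(mz)>0$ has weight at least 3. Finally, every single retired pentagon satisfies:

(R) If $u,v$ are joined by 1-edges to $u',v'$, all four are uncapped singletons, and $g$ meets neither $u'$ nor $v'$, then $x(u'v')=0$.
\end{enumerate}

The partition into singletons together with $x^0$ is a state. Only (S3) needs an argument. If $W+z\ne V$, then $\alpha+2-\zeta=x^0(\delta(W+z))\ge2$. If $W+z=V$, then $\alpha=s-s_z\ge s_z=2-\zeta$.

\begin{lemma}\label{lem:reduce}
If one of the constraints (S1)--(S3) is tight in a state, then there is a state in which the pair (number of live vertices, number of non-retired parts) is lexicographically smaller, or
\begin{enumerate}
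\item[(X1)] $V$ is the disjoint union of an antenna part and a critical set containing its apex.
\end{enumerate}
\end{lemma}
\begin{proof}
We first check that Lemma~\ref{lem:small} applies to unions of blocks. By (S0), $x$ on the edges at a block is a convex combination of through pairs. Extend $x$ into the block by the corresponding Hamiltonian paths. Let $S$ be a nonempty set of at most four live vertices. Then $x(\delta(S))\ge2$ if $S$ lies inside a block or is a union of blocks. Otherwise $S$ splits a block $B$, and by induction
\[x(\delta(S))\ge x(\delta(S\setminus B))+x(\delta(B\setminus S))-x(\delta(B))\ge2 .\]

If (S1) is tight for $U$, make $U$ a block, using Lemma~\ref{lem:small}(a).

Suppose (S2) is tight for $U$. By (S0), an antenna part sends at least as much value to its apex as to everything else. Hence adding to $U$ an antenna part whose apex is in $U$ does not increase the cut, and the set stays critical by Lemma~\ref{lem:closure}. Add all such parts. Either (X1) occurs, or we obtain a tight set, which we make a terminal. If it is a pentagon, take the decomposition of Lemma~\ref{lem:small}(b), and split into unpaired edges each pair whose edges go to the same live vertex. By Lemma~\ref{lem:small}(c), two vertices with unpaired edges do not form a dangerous triple, so (S4) holds.

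Suppose (S3) is tight for $(W,z)$. Adding to $W$ an antenna part $W_0$ whose apex is in $W$ changes $\zeta$ by $x(z,W_0)$ and lowers $\alpha$ by at least that much, so the constraint stays tight. Add all such parts, and make $W$ an antenna part with
\[x(mz)=\min\{\zeta,1\},\qquad x(mh)=1-x(mz),\qquad x(hz)=\max\{\zeta-1,0\}.\]
Tightness says exactly that $h$ has degree 1. In type (ii) we have $\zeta\ge1$, and $z$ becomes a capped singleton.

In all cases each constraint (S1)--(S3) of the new state is a constraint of the old state with the same values, with one exception. After a reduction of type (ii), a set may contain $z$ but not $W$. Then the 1-edge $mz$ leaves the set, which gives (S2) and (S3). It also gives $x(\delta(U))\ge x(\delta(U-z))\ge2$ in (S1). A capped vertex stays capped while it is a singleton, and has no other positive edge once it is in a larger block. So no dangerous triple appears at an old 5-terminal. Condition (S5) is preserved.
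\end{proof}

We assume until Proposition~\ref{prop:round} that (X1) never occurs, and fix a \emph{minimal} state. This is one that lexicographically minimizes, in this order, the numbers of live vertices, non-retired parts, dangerous triples and fractional edges, then minus the number of classes of value 1, and then the numbers of pairs and of unpaired edges in (S4).

By Lemma~\ref{lem:reduce}, none of (S1)--(S3) is tight in a minimal state. Moreover, if we move $x$ along a segment on which (S0), (S4) and (S5) hold, then none of them can become tight, so the endpoint is again a state. We use this without further mention.

\section{A minimal state is half-integral}\label{sec:half}
We group the positive edges at each node into \emph{sites}. The edges at a stop form one site. At a block, each class of value 1 is a site, and the remaining positive edges, if any, form one more. Every site has value 1 or 2. A site with a fractional edge has at least two edges, all of them fractional.

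\begin{lemma}\label{lem:half}
A minimal state has no dangerous triple. Its fractional edges have value $\frac12$ and form odd cycles that avoid the root and pass through each site at most once.
\end{lemma}
\begin{proof}
By minimality, splitting any pair of (S4) into unpaired edges violates (S4). So a pair at $C$ can be written $\{e,g\}$, where $e$ goes to a vertex $u$ with no unpaired edge to $C$, some triple $(C,u,v)$ is dangerous, and $v$ has an unpaired edge $f$ to $C$. Fix these choices for each pair, and call $e$ its \emph{protected edge} and $f$ its \emph{witness}. Note that $g\ne f$, because $\{e,f\}$ is not a through pair.

Regard a fractional edge of value $t$ between two 5-terminals as a path through two auxiliary stops, with values $t,1-t,t$. Our \emph{variables} are the coefficients in (S4) at the 5-terminals with fractional edges, and the values of all other fractional edges. Let $\Gamma$ be the graph on the sites with fractional edges that has one edge for each variable. A pair $\{e,g\}$ is represented by a copy of $g$, and any other variable by its own edge. The root is not a vertex of $\Gamma$, so root edges dangle. Since $f$ and $uv$ are edges of $\Gamma$, each variable affects only sites in its own component.

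No nonzero change of the variables preserves the values of all sites. Otherwise choose its sign so that the left side of~\eqref{eq:budget} does not increase, and move until a variable vanishes or an edge or class reaches value 1. This gives a smaller state. Hence each component of $\Gamma$ has at most as many edges as sites. It is a tree with at most one dangling edge, or it has exactly one cycle and no dangling edge.

We use the following observation.
\begin{enumerate}
\item[$(*)$] Let $D$ be a set of sites, none a 5-terminal, that induces a tree in $\Gamma$. Suppose all edges of $\Gamma$ leaving $D$ represent the same edge $\varphi$ at a 5-terminal. Then $\varphi$ is the witness of a pair whose protected edge ends in $D$.
\end{enumerate}
Indeed, some protected edge ends in $D$, since otherwise a site of $D$ would have only one fractional edge. Its edge $uv$ lies in $D$, so its witness is $\varphi$.

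\smallskip\noindent\emph{Case 1: some 5-terminal of $\Gamma$ is not on a cycle of $\Gamma$.}
Root its component at the cycle, at the dangling edge, or else at a 5-terminal. Let $C$ be a farthest 5-terminal off the cycle. By $(*)$, every child edge of $C$ is a witness. There is a child edge, because $C$ has degree at least two in $\Gamma$. So $C$ has exactly one pair $\{e,g\}$, represented by its parent edge, and its only other variable is the witness $f$. Each leaf below $f$ contains a protected edge, which must be $e$. Thus the sites at $u$ and $v$ are $\{e,uv\}$ and $\{f,uv\}$, and
\[x(e)=x(f)=x(g)=\tfrac13,\qquad x(uv)=\tfrac23 .\]

Suppose (R) fails for this ear, so $x(u'v')>0$. By (S1) we have $x(u'v')\le\frac13$. Lower $uu'$ and $vv'$ by $\frac13$, and raise $uv$ and $u'v'$ by $\frac13$. The only 5-terminal with a positive edge to $u$ or $v$ is $C$, and it has none to $u'$ or $v'$. So no dangerous triple appears, and $(C,u,v)$ disappears. This contradicts minimality.

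Otherwise retire $C$ with the ear $(u,v)$ and the option edge $g$, replacing $e,f,uv$ by two anchors. The new term in~\eqref{eq:budget} is zero. The cuts in (S1) do not decrease, and the remaining constraints (S2) and (S3) are unchanged. Neither $u$ nor $v$ has a positive edge to a node $m$, because neither is capped. We obtain a state with fewer non-retired parts, a contradiction.

\smallskip\noindent\emph{Case 2: every 5-terminal of $\Gamma$ is on a cycle, and there is a pair $\{e,g\}$, say at $C$.}
By $(*)$, every edge of $\Gamma$ that represents a pair lies on a cycle. Also, no edge is both unpaired and the edge $g$ of a pair. Otherwise its two copies would form the cycle, this would be the only pair in the component, and $(*)$ would give $g=f$. So each unpaired variable is the whole value of its edge.

Suppose $g$ can be given an unpaired part without violating (S4). With this new variable the component has more variables than sites, so some change increases it and preserves all sites. The component has no root edges. Move until an old variable vanishes or an edge or class reaches value 1. We lose a pair or a fractional edge, or gain a class of value 1, a contradiction.

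Hence $g$ goes to a vertex $u^*$ of a dangerous triple $(C,u^*,v^*)$ in which $v^*$ has an unpaired edge $f^*$. The cycle of the component is the triangle $g,u^*v^*,f^*$. So $C$ is its only 5-terminal, $\{e,g\}$ is its only pair, and its only possible leaf is the site at $u$. There are two possibilities.
\begin{itemize}
\item If $f\ne f^*$, each of the sites at $u,v,u^*,v^*$ has two edges, and the four edges at $C$ have value $\frac14$.
\item If $f=f^*$, the site at $v=v^*$ is $\{f,uv,u^*v\}$. Its value is $3-4x(e)$, and $0<x(e)<\frac12$. So $x(e)=\frac14$ and $v$ is a singleton. By (S1), $u$ and $u^*$ are not singletons joined by a 1-edge.
\end{itemize}
In both cases we can retire $C$ with these two ears, which is a contradiction as before.

\smallskip
Thus there are no pairs, and $\Gamma$ is the graph of fractional edges. Its degrees are at least two, so its components are cycles. They are odd, because an even cycle allows an alternating change. Hence all values are $\frac12$. All edges are unpaired, so by (S4) no triple is dangerous.
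\end{proof}

\section{The weight of the odd cycles}\label{sec:weights}
A \emph{selection} is a set of edges of the state graph with at most one edge at each stop, at most two edges from different classes at each block, and no cycle avoiding the root. Each missing edge at a stop or block is a \emph{defect}. A selection extends to disjoint paths through the non-retired parts, with at most one end for each defect in addition to the paid ends. This is clear for blocks and terminals. For an antenna part use (A3) if $mz$ and $hz$ are selected, and (A2) if $mz$ and another edge at $h$ are selected. Otherwise use (A1). A selected edge $mz$ or $hz$ is then discarded, and another edge entering $W$ is attached by deleting at most one path edge. Either operation adds at most one end and happens only when $m$ or $h$ has a defect.

A capped vertex $z$ together with its node $m$ behaves like a stop $\bar z$ adjacent to $h$. Taking alternate edges on an odd cycle gives two facts, valid whenever each antenna part involved appears with both of its nodes. An odd cycle of stops forms a critical set. An odd cycle of stops and one live vertex $z$ forms an antenna with apex $z$; for (A3), take both cycle edges at $z$. In both cases the paid ends add.

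We call the sites on the odd cycles of Lemma~\ref{lem:half} \emph{visits}. There are four kinds.
\begin{itemize}
\item A \emph{stop visit} is a terminal, or a node $m$ or $h$ with $x(mh)=\frac12$.
\item A \emph{plain visit} has both edges at one uncapped live vertex, its \emph{base}.
\item An \emph{antenna visit} is a node $h$ with $x(mz)=1$, with base $z$, or a capped vertex $z$, with base $h$. As an exception, if $z$ is anchored then $h$ has no base.
\item A \emph{split visit} has its edges at different vertices $a,b$ of a block $B$.
\end{itemize}
For a split visit, let $r$ be an endpoint in $B$ of the other site. Since $|B|\le4$ and $B$ has Hamiltonian paths from $r$ to both $a$ and $b$, the set $B-r$ has a Hamiltonian path from $a$ to $b$. In particular, if $|B|=3$ then $B$ is a triangle. If the other site is also split, at $r$ and $r'$, then $a,r,b,r'$ is a 4-cycle.

A single retired pentagon is \emph{open} if $x(g)=1$ and \emph{closed} if $x(g)=0$. We \emph{mark} the anchor at $u$ for an open pentagon and both anchors for a closed one. For a double pentagon we mark the anchors at $u$ and $u^*$, unless these are singletons joined by a 1-edge, in which case we mark those at $u$ and $v$. The base of a marked anchor is its vertex.

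The \emph{tooth} of a base is its remaining 1-edge, that is, the one other than the anchor or the edge $mz$ just mentioned. If the base lies in a larger block, its tooth is the first edge of a Hamiltonian path through the block.

To \emph{resolve} a cycle at a plain or split visit, select both cycle edges at that visit. To resolve it at an antenna visit, select neither, and select $hz$. In both cases the remaining visits are joined in consecutive pairs. Resolving leaves no defect on the cycle, but it saturates the base, whose tooth must then be dropped. For a split visit it uses the path from $a$ to $b$, and leaves $r$ to be covered in another way.

We now distribute the weight. Each live vertex supplies 1 and each terminal supplies its weight. In an antenna part $m$ supplies $\frac12$ and $h$ supplies the rest of the weight. Each slack or option edge of value 1 supplies $\frac12$. The claims on this supply are as follows.
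\begin{center}
\begin{tabular}{lll}
claimant & claim & amount\\\hline
stop visit & its own supply & $\ge\frac12$\\
plain visit, marked anchor & its base, and $\frac12$ from across its tooth & $\frac32$\\
antenna visit with a base & $m,h,z$, and $\frac12$ from across its tooth & $\ge\frac52$\\
antenna visit without a base & the supply of $h$ & $\ge\frac52$\\
split visit & all of $B$ except $\frac12$ & $|B|-\frac12$\\
unmarked anchor & $\frac12$ from its vertex & $\frac12$
\end{tabular}
\end{center}
A vertex or stop that is not claimed in full can give $\frac12$ along each of its edges. So the claims are compatible except in the following \emph{conflicts}. Each claimant is in at most one of them.
\begin{enumerate}
\item[(C1)] A node $h$ and its capped apex $z$ are both visits.
\item[(C2)] Two visits $h,h'$ have the same base $z$.
\item[(C3)] Two bases, each a singleton or a node $h$, are joined by a common tooth.
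\item[(C4)] One site of a block is a split visit, and the other is a visit, a marked anchor, or an edge $mz$ whose node $h$ is a visit.
\end{enumerate}

\begin{lemma}\label{lem:conflict}
Two visits in a conflict (C1)--(C3) lie on the same cycle. If both are plain, then they are the two neighbors of a 5-terminal on that cycle.
\end{lemma}
\begin{proof}
If they lie on different cycles, resolve both cycles at these visits and drop the common tooth. In (C1) there is no tooth and $hz$ serves both visits. In (C2) use $hz$ and replace $m'z$ by $m'h'$. If two plain visits lie on the same cycle, give their tooth the value $\frac12$, and give the odd arc between them the values $1,0,\dots,1$. This arc has at least three edges.

Move $x$ to the resulting vector, which has fewer fractional edges. Conditions (S0) and (S5) hold on the way, and capped vertices stay capped. A dangerous triple can appear only if a 5-terminal has positive edges to both ends of the tooth. Unless this happens we obtain a smaller state.
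\end{proof}

The conflicts are settled as follows. In (C1) the two visits share at least 2 equally. In (C2), and in (C3) between two visits that are not both plain, they share at least 3 equally. Two conflicting plain visits $u,v$ and the 5-terminal $C$ between them are treated as one \emph{compound visit} of weight $\frac52$. It behaves like a stop, because it can be covered as $u$--$v$--$C$ or as $v$--$u$--$C$. The cycle remains odd.

In (C4) between two visits, the split visit is \emph{short}. It receives $|B|-\frac32$, or 2 if both visits are split. In a conflict involving a marked anchor, one anchor is \emph{short} by 1 and the other claimant is paid in full. The \emph{weight} of a cycle is the total received by its visits.

\begin{lemma}\label{lem:weight}
Let $Z$ be one of the odd cycles.
\begin{enumerate}
\item[(a)] If $Z$ has a split visit, its weight is at least $\frac92$ once that visit is paid in full.
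\item[(b)] Suppose $Z$ has no split visit and has weight less than $\frac92$. Then either $Z$ is a \emph{free triangle}, consisting of a 5-terminal and two plain visits whose bases are joined to it by a through pair, or the following holds.
\end{enumerate}
\begin{enumerate}
\item[(X2)] $V$ is critical and consists of the parts met by $Z$, together with the antenna parts and apexes of its antenna visits. Moreover, $Z$ consists of
\begin{enumerate}
\item[(K1)] stop visits and at most one conflict (C1), or
\item[(K2)] a compound visit and two visits of weight $\frac12$, or
\item[(K3)] a conflict (C2) and a 5-terminal.
\end{enumerate}
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The claim can fail only if the block is a triangle $\{a,b,r\}$ and $Z$ has just two other visits $T,T'$, each of weight $\frac12$, adjacent to $a$ and $b$ respectively. Then $a,b,T,T'$ form an antenna of weight 3 with apex $r$. For (A1) use $T$--$a$--$b$--$T'$, and for (A3) use $T$--$a$--$r$--$b$--$T'$. For (A2) with $p$ in $T$ use $T'$--$b$--$a$--$r$, and with $p=a$ use $a$--$T$ and $r$--$b$--$T'$. The other cases are symmetric. This antenna is admissible of type (ii) and has $\alpha=0$ and $\zeta=1$, contrary to (S3).

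(b) Call a plain or antenna visit \emph{outer} if it is not in a conflict (C1)--(C3) with another visit. Recall that the stop visits $m,h$ occur together, next to a visit at their apex.

If $Z$ has at least two outer visits, it consists of two plain visits and a 5-terminal. The triple is not dangerous, so $Z$ is a free triangle.

Suppose $Z$ has exactly one outer visit. If it is plain, with base $z$, the other visits weigh less than 3. They are stop visits or a single conflict (C1), so they form an antenna with apex $z$. This antenna is not a single part, because $x(mh)x(hz)=0$. If the outer visit is an antenna visit, the others are two 5-terminals $C,C'$. When the visit is $z$, we take the antenna $(C\cup C',z)$. When it is $h$, we take $(W\cup C\cup C',z)$. Here (A1) uses $mh$ and $CC'$, (A2) uses $mz$ and one edge of $Z$, and (A3) uses $mz$, $hz$ and $CC'$. In every case the antenna is admissible with $\alpha=0$ and $\zeta=1$, contrary to (S3).

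Suppose $Z$ has no outer visit. By the weights, it has one of the forms (K1)--(K3), or it consists of a 5-terminal and a conflict (C3) between an antenna visit and a plain visit at some vertex $w$. In the last case $h,\bar z,w$ form a triangle. So $(W+z,w)$ is an admissible antenna with $\alpha=\frac12$ and $\zeta=\frac32$, and (S3) is tight, a contradiction.

In the remaining cases, the set $H$ described in (X2) is critical. An end at any visit is obtained by taking alternate edges of $Z$. For an end in the 5-terminal of a compound visit, use $uv$ and the cycle edges leaving the visit. For an end at $z$ in (K3), use $mz$, $m'h'$, and the edge from $h$ to the 5-terminal. Since $H$ is admissible and $x(\delta(H))=0$, condition (S2) gives $H=V$.
\end{proof}

\section{Rounding a minimal state}\label{sec:round}
We begin by selecting all 1-edges. They join the blocks and stops into \emph{fragments}, where connections through the root are not counted.

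\begin{lemma}\label{lem:frag}
Every fragment is a path, and two consecutive visits of a cycle are not the two ends of one fragment.
\end{lemma}
\begin{proof}
Otherwise the fragment is a union $U$ of at least two blocks, without anchors, such that $G[U]$ is Hamiltonian and $x(\delta(U))\le1$. We have $U\ne V$ because $G$ is not Hamiltonian. So (S1) fails, or (S2) fails or is tight.
\end{proof}

The next lemma says how the retired pentagons are put back. We write $u$--$C$ for a path that enters $C$ from $u$, covers $C$ and ends there.

\begin{lemma}\label{lem:retired}
Given paths in which the anchors and option edges are treated as edges to the root, the retired pentagons can be restored without creating a cycle. A closed or double pentagon adds two ends, and an open one adds one. If the tooth of one marked anchor of a pentagon is dropped, that pentagon adds one end fewer. For an open pentagon this last statement requires that linking $g$ to the anchor at $v$ creates no cycle.
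\end{lemma}
\begin{proof}
For a closed pentagon use $u$--$C$ and let $v$ be an end. If the tooth at $u$ is dropped, use $v$--$u$--$C$, and symmetrically for $v$.

For an open pentagon use $g$--$C$ and the edge $uv$. If $uv$ lies on a cycle, use $g$--$C$--$u$ instead and let $v$ be an end. If the tooth at $u$ is dropped, use $g$--$C$--$u$--$v$.

For a double pentagon with $v\ne v^*$, treat $(u,v)$ as in the closed case and add $u^*v^*$. If this edge lies on a cycle, delete it and continue the path from $u$ through $C$ to $u^*$. A drop at $u^*$ is symmetric. When $v$ is marked, $uu^*$ is a 1-edge, so $u^*v^*$ lies on a path ending in $C$ and no replacement is needed. If $v=v^*$, use $u$--$v$--$C$ and let $u^*$ be an end, or use $u^*$--$v$--$u$--$C$ if the tooth at $u$ is dropped.

Each replacement merges a cycle with a path, so all cycles disappear.
\end{proof}

\begin{proposition}\label{prop:round}
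Either $9\mu\le n+5s$, or (X1) or (X2) occurs.
\end{proposition}
\begin{proof}
Assume that neither (X1) nor (X2) occurs. To \emph{join} two consecutive visits is to select the edge between them, which merges their fragments. A visit that receives no edge is \emph{exposed} and costs $\frac92$. We show that the weights of the visits pay for all exposures and all short anchors.

A visit is \emph{light} if its weight is less than $\frac32$, and \emph{heavy} otherwise. An \emph{outlet} is the option edge or the unmarked anchor of an open pentagon. A fragment is \emph{dead} if it ends in a stop, a compound visit, a marked anchor or an exposed visit. No later step puts a dead fragment on a cycle.

Initially, give the unclaimed supply of each fragment to a visit at one of its ends, if there is one. In Steps 1--3, when a cycle is resolved, each joined visit passes its weight to the other end of its fragment. If it is in conflict with a short claimant, the weight goes to that claimant, which is then no longer short. (This is the same rule unless the visit is an antenna visit, whose fragment is dead.) We maintain two invariants.
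\begin{enumerate}
\item[(I1)] The fragment of a light visit is dead.
\item[(I2)] If a fragment that is not dead was formed by merging, each of its ends has received an extra unit. A visit at such an end has weight at least $\frac52$.
\end{enumerate}
By Lemma~\ref{lem:frag}, two consecutive visits that are the ends of one fragment therefore weigh at least $\frac52$ each. Also, a fragment between two outlets has a spare unit. For an original fragment this is the unclaimed $\frac12$ at each end.

\smallskip\noindent\emph{Step 1: short anchors.}
Take a short anchor. If its pentagon is open and the two outlets are the ends of one fragment, pay with the spare unit of that fragment.

Otherwise, if the conflict is with another anchor, drop the common tooth. If this would close a cycle through the links of Lemma~\ref{lem:retired}, then that cycle contains a fragment between two outlets, and we pay with its spare unit instead. No spare unit is used twice, because an open pentagon has only one marked anchor.

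The remaining case is a conflict with a visit $N$ on a cycle $Z$. If $Z$ keeps weight at least $\frac92$ when $N$ gives up one unit, pay with that unit. If not, drop the tooth and resolve $Z$ at $N$. We claim that this closes no cycle.

The other visits of $Z$ weigh less than 4. If at most one of them is heavy, all new edges lie in dead fragments. Otherwise $Z$ is a triangle $N,a,b$, the visit $N$ is plain, and $a$ and $b$ weigh less than $\frac52$ each. A new cycle would then use the fragments of $a$ and $b$, which must be original and distinct. They must end at the two outlets $g$ and $v$ of the pentagon. An original fragment with $\ell$ vertices gives its visit the weight $\ell+\frac12$ if it ends at $g$, and $\ell-\frac12$ if it ends at $v$. So one of $a,b$ is a singleton incident with $g$, and the other is a singleton $v'$ joined to $v$ by a 1-edge. With $u'$ the base of $N$ we have $x(u'v')=\frac12$, contrary to (R).

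Each drop saves an end by Lemma~\ref{lem:retired}. These $\frac92$ units pay for the present shortage, for the shortage in any other conflict at the same pentagon, and for the two units that (I2) requires when outlets are linked. So each pentagon has at most one drop.

\smallskip\noindent\emph{Step 2: free triangles.}
Call a remaining cycle \emph{poor} if its weight is less than $\frac92$. A poor cycle has not given up any weight, so Lemma~\ref{lem:weight} applies to it. Resolve each poor free triangle by joining its two plain visits through the 5-terminal. They are not the ends of one fragment, since they weigh less than 5 together.

\smallskip\noindent\emph{Step 3: short split visits.}
Each remaining poor cycle $Z$ has a short split visit $N$, in conflict with a visit $N'$ on a remaining cycle $Z'$. We have $Z'\ne Z$. Indeed, two sites of one block are not consecutive, so a cycle through both has at least five visits and weight at least $\frac92$. The same bound on the weight is immediate if $N'$ is an antenna visit.

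We treat first the conflicts in which both cycles are poor. If $Z'$ keeps weight at least $\frac92$ when $N'$ pays the shortage of $N$, let it do so. Then expose $N$ and join the other visits of $Z$ in pairs. Lemma~\ref{lem:weight}(a) pays for this. The visit $N'$ keeps at least $\frac12$, and its fragment is dead. If $Z'$ would not keep this weight, resolve $Z$ at $N$ and $Z'$ at $N'$.

No cycle is closed. At most one visit of $Z$ other than $N$ is heavy, so the new paths of $Z$ are dead. On $Z'$ the only possible exception is a triangle $N',a,b$ with $a,b$ heavy and of total weight less than 4, and these are not the ends of one fragment. If $N$ and $N'$ are both split, the block is covered by one of the two perfect matchings of its 4-cycle. We choose one that does not join the heavy neighbor of $N$, if any, to the other end of its own fragment.

No cycle becomes poor in this step. Because of the order of treatment, no weight that a poor cycle needs has already been spent. So afterwards every remaining cycle has weight at least $\frac92$.

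\smallskip\noindent\emph{Step 4: cycles with a light visit.}
If no two heavy visits are consecutive, expose one visit and join the others in pairs. Otherwise take a shortest maximal run of at least two heavy visits, and number the visits $N_1,\dots,N_k$ starting with this run. Then $N_k$ is light.

Process the visits in order. If the next two are not the ends of one fragment, join them as a \emph{couple}. When both are heavy, pass one unit to each end of the new fragment. If the next two are the ends of one fragment, expose the first and join the second to its successor. These three visits form a \emph{trio}, and their fragment is dead. Each couple leaves a surplus of at least 1. Each trio leaves at least $5+\frac12-\frac92=1$, and at least 2 if its last visit is heavy.

We are done unless $N_k$ is left over, in which case the number of trios is even. If the first group is a trio, join $N_k$ to $N_1$. Assume now that it is a couple.

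If there is no trio, replace $N_1N_2$ by $N_kN_1$ and expose $N_2$. This recovers the two units passed on by the first couple. For $k=3$ the weight of the cycle pays for the exposure. For $k\ge5$ we have at least $\frac72+1$ available.

If there are at least two trios, expose $N_k$, which needs a surplus of 4. This is available unless there are exactly three groups and both trios end in a light visit. But then the first run has length four and the last trio contains a run of length two, contrary to our choice.

\smallskip\noindent\emph{Step 5: the remaining cycles.}
Here all $k$ visits are heavy, and we argue as in \cite[Lemma 3.1]{QSWZ}. Since $k$ is odd, the fragment of some visit $N_1$ has its other end off the cycle. If $k=3$, join $N_1N_2$. If $k\ge5$, join $N_1N_2$ and $N_3N_4$, unless $N_3,N_4$ are the ends of one fragment, in which case join $N_kN_1$ and $N_2N_3$. Among each further three consecutive visits one join is possible. We make at least $k/3$ joins and expose at most $k/3$ visits, at a cost of at most $\frac32k$.

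\smallskip
It remains to add up. Let $P$ be the number of paid ends and $\sigma$ the number of slack 1-edges. Let $r_c,r_o,r_d$ be the numbers of closed, open and double pentagons. The total supply is
\[n-\tfrac92P-5(r_c+r_o+r_d)+\tfrac12(\sigma+r_o).\]
The anchors claim $3r_c+2r_o+4r_d$. The rest, together with the saved ends, has paid for the exposures. Apart from exposures and savings there are at most $P+\sigma+2r_c+r_o+2r_d$ ends. Hence
\[9\mu\le n+5\sigma+r_c-2r_o\le n+5s\]
by~\eqref{eq:budget}.
\end{proof}

In the cases (X1) and (X2) the set $V$ is critical, so $9\mu\le n+3$. This proves Theorem~\ref{thm:cover} for $s\ge\frac35$, and gives in general a tour of cost at most $\frac{10}9$ times the LP value plus $\frac13$.

\section{An upper bound of $\frac{10}9$ on the integrality gap}\label{sec:exact}
Let $s<\frac35$. We repeat the proof with a restricted class of states, so that in the cases (X1) and (X2) a path can be routed through a pentagon. This saves a paid end.

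An edge of $G$ leaving a pentagon $C$ is \emph{useful} at $C$ if it forms a through pair with another edge of $G$. Suppose $C$ has a useful edge into a set $X$ and a useful edge to a vertex outside $X$. By Lemma~\ref{lem:small}(c), some through pair of edges of $G$ has one edge going into $X$ and the other going to a vertex $y\notin X$. We call this \emph{routing $C$ at $X$}.

A set $W$ with $2j$ paid ends \emph{has an exit} if, for some $y\notin W$, the set $W+y$ has a cover by at most $j$ paths with $y$ as an end. We have the following rule.
\begin{enumerate}
\item[(E)] If $W_0$ has an exit and $(W,z)$ is an antenna with $W+z$ disjoint from $W_0$, then $W\cup W_0$ has an exit.
\end{enumerate}
Indeed, if $y\notin W$ we add the cover (A1). If $y\in W$ we glue on the cover (A2) for $p=y$, in which $z$ is an end.

An antenna is \emph{tame} if it satisfies two conditions. If its weight is at most 3, then $W$ has an exit. If its weight is 1, then $W$ consists of two pentagons that are joined to each other and to $z$ by edges useful at these pentagons. From now on only tame antennas are admissible or allowed as parts. By (E), the antennas built in Lemma~\ref{lem:reduce} are tame, so that lemma remains true.

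A state is \emph{clean} if every positive edge of $G$ leaving $C$ is useful at $C$, whenever $C$ is a 5-terminal or a pentagon of live vertices none of which is an apex. No change of state in Sections~\ref{sec:states}--\ref{sec:weights} raises an edge of $G$ from zero, so all of them preserve cleanness.

\begin{lemma}\label{lem:clean}
There is a clean state, or (X1) occurs.
\end{lemma}
\begin{proof}
Let $C$ be a pentagon with cycle $p,a,q,r,b$, and suppose an edge at $p$ is not useful. Then no edge of $G$ leaves $C$ at $a$ or $b$. By Lemma~\ref{lem:small}(b), the edges that are not useful have total $x^0$-value at most $s$, since they are paired with slack edges. The edges of $G$ leaving $C$ have value at least $2-s/2>s$. So there is a through pair of edges of $G$, necessarily at $q$ and $r$. Hence $C$ has no Hamiltonian path from $p$ to $q$ or to $r$, which excludes the chords $ab,ar,bq$. Thus $a$ and $b$ have degree two in $G$. No third neighbor of $p$ has degree two, since otherwise $x^0(\delta(p))\ge3-s$.

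Start from $x^0$. While the state is not clean because of such a vertex $p$, lower all edges of $G$ at $p$ other than $pa,pb$ to zero, adding slack at their other endpoints. At the same time raise $pa$ and $pb$ by the same total amount, keeping them at most 1 and removing slack at $a$ and $b$. The degree constraints make this possible, and the total slack is unchanged. If (S2) or (S3) becomes tight on the way, apply Lemma~\ref{lem:reduce} to that constraint and continue. A lowered edge is never raised, so the process ends.

Condition (S1) holds at the end of each move, and hence throughout it. Indeed, a set of at most four vertices that meets $\{a,p,b\}$ then contains one of these vertices with at most one positive edge inside the set. Removing that vertex does not increase the cut, and we can repeat.

Finally, no 5-terminal is created, so (S4) is vacuous. Let $C'$ be a live pentagon, and let $t$ and $t'$ be the $x^*$-values of the cost-2 edges inside it and leaving it. Initially the edges of $G[C']$ have value at most $4-t$. They are raised by at most the initial slack in $C'$, which is $2t+t'$. So their value stays at most $4+s/2$, and $x(\delta(C'))\ge2-s>1$.
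\end{proof}

Now take a state that is minimal among the clean states. The only place where we applied (S3) to particular antennas is Lemma~\ref{lem:weight}.

\begin{lemma}\label{lem:tame}
The antennas used in the proof of Lemma~\ref{lem:weight} are tame.
\end{lemma}
\begin{proof}
The cycle edges at a 5-terminal are useful, because the state is clean. This gives the condition for weight 1, which occurs only for two 5-terminals. We list the sets $W$ of weight at most 3 and find their exits.

\emph{Two terminals $T,C$, where $C$ is a 5-terminal.} Route $C$ at $T$ and use $T$--$C$--$y$.

\emph{An antenna part of weight 1, together with two 5-terminals or a second such part.} Use (E) and the previous case.

\emph{Four 5-terminals $T_1,\dots,T_4$, in this order along the cycle.} Route $T_2$ at $T_1$. If $y\notin W$, add the path $T_3$--$T_4$. If $y\in T_3$, use $T_1$--$T_2$--$T_3$ and $T_4$--$z$. If $y\in T_4$, then $T_2\cup T_3\cup T_4$ is a critical set for which (S2) is tight, a contradiction.

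\emph{An antenna part $T\cup T'$ of weight 1 together with its apex $z_1$, which has a neighbor outside $W$.} Route $T$ at $z_1$. If $y\in T'$, use $T'$--$T$--$z_1$ and continue to that neighbor. Otherwise use $T'$--$z_1$--$T$--$y$.

\emph{The set in part (a).} It consists of $a,b$ and two adjacent pentagons $T,T'$, which may together form an antenna part with apex $a$. Name them so that $T'$ is adjacent to $b$. Then $T$ has useful edges to $a$ and to $T'$. Route $T$ at $a$. If $y=b$, use $T'$--$b$--$T$--$a$--$r$. If $y\in T'$, use $T'$--$T$--$a$--$b$--$r$. Otherwise use $T'$--$b$--$a$--$T$--$y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
By Lemmas~\ref{lem:clean} and~\ref{lem:tame}, Proposition~\ref{prop:round} holds in the restricted setting. It remains to treat (X1) and (X2). In both cases $V$ is critical, and there are more than $\frac92$ vertices for each paid end. So it suffices to find a cover with no more ends than are paid for.

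In (X1), if the antenna part has weight at least 4, then $V$ has weight at least $\frac92$ and $9\mu\le n$. Otherwise the antenna part has an exit $y$. Glue its cover to a cover of the critical set with end $y$.

In (X2) there are three forms.

(K1) If $Z$ has no 5-terminal, it consists of a terminal of weight $\frac32$ and a conflict (C1) whose antenna part $W$ has weight 1. The set $W+z$ has an exit by the proof of Lemma~\ref{lem:tame}, and we glue as before.

Otherwise write $Z$ as $C,T_1,\dots,T_{2k}$ with $C$ a 5-terminal. If there is a conflict (C1), we may take $T_1=h$ and $T_2=\bar z$. This is clear for a triangle. The only other possibility has five visits, the three others being 5-terminals, or one 5-terminal and stop visits $m',h'$ with apex $z$. There $h$ and $\bar z$ are consecutive, since otherwise they would form a tight critical set with the 5-terminal between them. The other neighbor of $h$ is then a 5-terminal.

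Route $C$ at $T_1$, and let the second edge go to $T_i$. If $i$ were odd, then $C,T_i,\dots,T_{2k}$ would be an odd cycle of terminals for which (S2) is tight. So $i$ is even, and the remaining visits can be joined in consecutive pairs.

(K2) Let the compound visit be $u,C_0,v$. Suppose the other visits are 5-terminals $C_1$ and $C_2$, adjacent to $u$ and $v$ respectively. Route $C_1$ at $u$. According as $y=v$, $y\in C_0$ or $y\in C_2$, use
\[C_0\text{--}u\text{--}C_1\text{--}v\text{--}C_2,\qquad C_0\text{--}C_1\text{--}u\text{--}v\text{--}C_2,\qquad C_2\text{--}C_1\text{--}u\text{--}v\text{--}C_0 .\]
If the other visits are $m$ and $h$, with apex $u$ say, route $C_0$ at $v$. Use $m$--$u$--$C_0$--$v$--$h$ if $y=u$, and $h$--$C_0$--$v$--$u$--$m$ otherwise.

(K3) Route the 5-terminal $C$ at the antenna part of $h$. If $y=z$, use $h$--$C$--$z$--$m$ and $m'h'$. Otherwise use $h$--$C$--$h'$ and $m$--$z$--$m'$.

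In every case there is no defect and no cycle. Hence $9\mu\le n$.
\end{proof}

Together with the example on nine cities, this proves Theorem~\ref{thm:main}.

\section{Open questions and conclusions}\label{sec:conc}
The instance on nine cities is a worst case for the subtour LP in the 1,2-TSP. Our proof is an existence proof, since (S2) and (S3) range over exponentially many sets and we choose a minimal state. It would be interesting to turn it into a polynomial-time rounding algorithm.

Qian et al.~\cite{QSWZ} also consider the LP strengthened by the 2-matching inequalities. Theorem~\ref{thm:main} lowers their bound of $\frac{11}9$ for it to $\frac{10}9$. These inequalities cut off the LP solution of the example on nine cities, and we do not know the exact gap of the stronger LP. We also do not know the gap for the directed 1,2-TSP, where Mnich and M\"omke~\cite{MM} give a lower bound of $\frac65$.

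\appendix
\section{Proof of Lemma~\ref{lem:small}}\label{app:small}
For $v\in U$, let $d_v$ be the value of the edges of $\delta(U)$ at $v$. Let $K$ be the graph on $U$ in which two vertices are adjacent if they are the ends of a Hamiltonian path of $G[U]$.

(a) Contracting everything outside $U$ gives a point of the subtour polytope on at most five cities, which is a convex combination of tours. So $d$ is a convex combination of edges of $K$. The graph $G[U]$ is a path, a triangle, a triangle with a pendant edge, a 4-cycle, $K_4$ minus an edge, or $K_4$. Apart from isolated vertices, $K$ is then $K_2$, $K_3$, $K_{1,2}$, $K_{2,2}$, $K_{1,1,2}$ or $K_4$, respectively. Each of these is complete multipartite, and its color classes give the required classes.

(b) By the fractional form of Hall's theorem, $d$ is a nonnegative combination of edges of $K$ if $d(I)\le d(N_K(I))$ for every independent set $I$ of $K$. We can then distribute the coefficients proportionally over the edges of $\delta(U)$. Since $K$ contains the 5-cycle, $|I|\le2$. Write the cycle as $p,a,q,r,b$.

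Let $I=\{p,q\}$. Then $ar$ and $ab$ are not edges of $G$. So the edges leaving $\{a\}$ and $\{r,b\}$ go to $p$, to $q$ or out of $U$, and
\[4\le x(\delta(a))+x(\delta(\{r,b\}))\le(4-d_p-d_q)+d_a+d_r+d_b .\]
This is the required inequality.

Let $I=\{p\}$. If exactly one of $q,r$ is a neighbor of $p$ in $K$, the inequality follows from the previous case. If both are, it follows from $2\le x(\delta(U-p))=2-d_p+d(U-p)$. If neither is, then $a$ and $b$ have degree two in $G[U]$. So $x(pa)\ge1-d_a$ and $x(pb)\ge1-d_b$, and therefore $d_p\le d_a+d_b$.

(c) If the two pairs share an endpoint in $U$, take the edge of the first pair at that endpoint and the other edge of the second pair. Otherwise their endpoints are two disjoint pairs of vertices of a 5-cycle. Some edge of the cycle joins these two pairs, and that edge belongs to $K$. \qed

\end{document}
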